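\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
\newcommand{\sG}{\mathsf G}
\newcommand{\cO}{\mathcal O}
\newcommand{\inv}{\operatorname{inv}}

\title{Tracy--Widom asymptotics in the upper triangular matrix walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The upper triangular matrix walk is the random walk on $n\times n$ unitriangular
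matrices over $\Fq$ that adds a random multiple of a row to the row above it. We
determine its cutoff window and limit profile when $q\ge n^{2/3}(\log n)^\alpha$
for an absolute constant $\alpha$. The total variation distance to equilibrium at
time $2n+2^{1/3}n^{1/3}x$ converges to $1-F_1(x)$, where $F_1$ is the GOE
Tracy--Widom distribution. The exponent $2/3$ cannot be lowered. We treat the
corner ranks of the matrix as colored height functions, and obtain $F_1$ from the
shift invariance argument that Bufetov, Gorin, and Romik developed for the oriented
swap process. The main new tool is a comparison, accurate to third order in $1/q$,
between the matrix walk and a Hecke algebra walk on flags.
\end{abstract}

\maketitle

\section{Introduction}

Let $U_n$ be the group of $n\times n$ upper triangular matrices with ones on the
diagonal and entries in the finite field $\Fq$. The \emph{upper triangular matrix
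walk} $(X_t)_{t\ge0}$ starts from the identity matrix. Each $k\in\{1,\dots,n-1\}$
carries an independent Poisson clock of rate $1$. When this clock rings, we multiply
row $k+1$ by a uniformly random element of $\Fq$ and add the result to row $k$. The
uniform measure on $U_n$ is stationary. We are interested in the total variation
distance $d_n(t)$ between this measure and the law of $X_t$, as $n\to\infty$.

This walk and its relatives are a standard test case for mixing on nilpotent groups;
see \cite{St,ADS,NS}, and \cite{HO,HHS} for recent work on cutoff for walks on such
groups. Coppersmith and Pak \cite{CP} showed that the mixing time has order $n$ when
$q$ exceeds a suitable power of $n$, for instance when $q>2n^3$. Peres and Sly then
obtained a bound without any restriction on the size of the field.

\begin{theorem}[\cite{PS}]
There is a constant $C$ such that $d_n(Cn\log q)\to0$ as $n\to\infty$, for any choice
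of primes $q=q(n)$.
\end{theorem}

These results leave open how $d_n$ passes from $1$ to $0$. A single column of $X_t$
evolves as the East process, which has cutoff with a window of order at most
$n^{1/2}$ \cite{GLM}. Ganguly and Martinelli \cite{GM} extended the cutoff to any
fixed number of columns. Working with $q=2$, they asked whether the whole matrix has
cutoff, and whether it mixes at the same time as one column
\cite[Section 2.2]{GM}. We know of no earlier determination of the window or the
profile for the whole matrix, for any choice of $q$.

Our main result gives the location, the window and the profile over large fields.
Let $F_1$ denote the GOE Tracy--Widom distribution function.

\begin{theorem}\label{thm:main}
There is an absolute constant $\alpha$ with the following property. If $q=q(n)$ is a
sequence of prime powers with $q\ge n^{2/3}(\log n)^\alpha$, then for every real $x$
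\begin{equation}\label{eq:main}
 \lim_{n\to\infty}d_n\bigl(2n+2^{1/3}n^{1/3}x\bigr)=1-F_1(x).
\end{equation}
\end{theorem}

The hypothesis on $q$ is optimal up to the logarithmic factor, and one half of
\eqref{eq:main} holds over every field.

\begin{theorem}\label{thm:lower}
For every sequence of prime powers $q=q(n)$ and every real $x$,
\[
 \liminf_{n\to\infty}d_n\bigl(2n+2^{1/3}n^{1/3}x\bigr)\ge 1-F_1(x).
\]
If $q\le Cn^{2/3}$, the right side can be replaced by $1-F_1(x-2^{2/3}/C)$. In
particular, \eqref{eq:main} then fails.
\end{theorem}

The source of $F_1$ is the \emph{oriented swap process} of \cite{AHR}. Bufetov, Gorin,
and Romik \cite{BGR} expressed its absorption as the simultaneous saturation of a
family of height functions, one for each color. They transferred this event to the
infinite lattice and computed its probability using the shift invariance of
\cite{BGW}. We follow the same plan, with ranks of submatrices of $X_t$ as the height
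functions. Tracy--Widom profiles were found earlier for the exclusion process and the
biased card shuffling \cite{BN,Z}, which are walks on Hecke algebras \cite{DR,Bu}.
The matrix walk is not of this type, and the ranks of $X_t$ do not form a Markov chain.

The connection is easy to see for generic coefficients. By Lusztig's parametrization
\cite{Lu}, a generic product of our row operations is a generic element of $U_n$
exactly when the sequence of rows contains a sorting network. (Genericity is also
used to study transvection walks over large fields in \cite{BJN}.) For $q\gg n^2$
no degenerate coefficient is drawn before time $3n$. At the other end of our range,
however, about $n^{4/3}$ steps are degenerate, and a uniform matrix has about
$n^{1/3}$ vanishing corner minors.

To handle this, we view $X_t$ as a flag. A step resamples one subspace among $q$ of
its $q+1$ possible values. If all $q+1$ values are allowed, we get a \emph{free} walk,
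whose law is uniform given the ranks. Freeing one step changes the law of the
trajectory by a relative entropy of order $1/q$. We show that it changes the law of
the \emph{endpoint} only by $q^{-3}$, up to logarithms, because the nearby steps hide
which value was chosen. There are about $n^2$ steps, so the two walks can be compared
when $q\gg n^{2/3}$.

We do not prove a matching upper bound for smaller $q$. In particular, the questions
of \cite{GM} for $q=2$ are not addressed here.

\subsection*{Conventions}
We put $\ell=\lceil\log^2n\rceil$ and assume that $n$ is large. The letters $c,C$
denote positive absolute constants. We write $A\lesssim B$ if $A\le(\log n)^CB$. An
event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability
$O(n^{-C})$ for every $C$.

\section{Shift invariance}\label{sec:shift}

Place independent Poisson clocks of rate $\lambda\in[\frac12,1]$ at the sites of $\Z$.
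A \emph{ring} is a pair $(k,t)$ such that the clock at $k$ rings at time $t$. Consider
paths that make instantaneous nearest-neighbor steps and never occupy a site at the
moment when its clock rings. For $s\le t$, let
\[
 D(a,s;b,t)=\text{the least number of steps of such a path from $(a,s)$ to $(b,t)$}.
\]
This is a standard way to encode the colored TASEP; see, e.g., \cite{DZ}. The function
$h(k)=D(a,s;k,t)$ equals $|k-a|$ when $t=s$ and has increments $\pm1$. At a ring at $k$
it is updated by the \emph{forward rule}
\begin{equation}\label{eq:fwd}
 h(k)\ \mapsto\ \min\bigl(h(k-1),h(k+1)\bigr)+1 .
\end{equation}
Thus $h(k)-h(k-1)=1-2\eta(k)$, where $\eta$ is the TASEP started with particles on
$(-\infty,a]$. An optimal path can always be chosen \emph{lazy}: before time $t$ it
steps only when the clock at its current site is about to ring, and at time $t$ it
walks straight to $b$.

Let $T_N$ be the point-to-line passage time in last passage percolation with
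independent exponential weights of mean $1$. That is, $T_N$ is the largest weight of
an up-right path from $(1,1)$ to the line $i+j=N$.

\begin{theorem}[\cite{BGR}]\label{thm:BGR}
For $\lambda=1$, $N\ge2$ and $t\ge0$,
\[
 \Prob\bigl(D(a,0;N-a,t)\ge N\text{ for }1\le a\le N-1\bigr)=\Prob(T_N\le t).
\]
Moreover, $(T_N-2N)/(2^{1/3}N^{1/3})$ converges in distribution to $F_1$.
\end{theorem}

In the notation of \cite{BGR} we have $D(a,0;k,t)=k-a+2h_{\le a\to\ge k+1}(t)$, so the
event above is the one in Section 3.2 of that paper. It involves $N-1$ different
colors, and shift invariance replaces it by an event about a single color. The limit
theorem for $T_N$ is taken there from \cite{BZ}.

We need this identity with some room on either side.

\begin{corollary}\label{cor:shift}
For every integer $r$ with $n+2r\ge2$,
\[
 \Prob\Bigl(\min_{a\in\Z}D(a,0;n-a,t)\ge n+2r\Bigr)=\Prob(T_{n+2r}\le\lambda t).
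\]
\end{corollary}

\begin{proof}
Translate space by $r$, rescale time, and take $N=n+2r$. The conditions with
$a\notin[1,N-1]$ hold automatically, since $D(a,0;N-a,t)\ge|N-2a|$.
\end{proof}

We call the clocks \emph{regular} if the following hold in $[-n^2,n^2]\times[0,4n]$.
\begin{itemize}
\item[(R1)] Each clock rings at least once and at most $3\ell$ times in each time
interval of length $\ell$.
\item[(R2)] No time interval of length $u\ge\ell$ contains rings at $10u$ consecutive
sites, occurring in order from left to right or from right to left.
\end{itemize}
By Poisson tail bounds the clocks are regular w.o.p. By (R2), a lazy path moves by at
most $10u$ in time $u\ge\ell$, apart from its final walk.

\section{The walk on flags}

\subsection{Flags and their height functions}

A \emph{flag} in an $n$-dimensional space over $\Fq$ is a chain
$\sG=(\sG_0\subset\dots\subset\sG_n)$ of subspaces with $\dim\sG_k=k$. For subspaces
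$A,B$ put $\delta(A,B)=\dim(A+B)-\dim(A\cap B)$. The \emph{heights} of $\sG$ relative
to a flag $\sF$ are
\[
 h(a,k)=\delta(\sF_a,\sG_k)\ \le\ \bar h(a,k):=n-|k-(n-a)|.
\]
We call $a$ the \emph{color} and $k$ the \emph{level}. The heights have increments
$\pm1$ in $k$, equal $\bar h$ at $k=0,n$, and equal $|k-a|$ if $\sG=\sF$.

The \emph{position} of $\sG$ relative to $\sF$ is the permutation $\sigma$ defined by
\[
 \dim(\sG_k\cap\sF_{n-i})=\#\{x\le k:\sigma(x)>i\}.
\]
The flags are \emph{opposite} if $\sigma$ is the identity, or equivalently if
$h=\bar h$. We use two standard facts about the Bruhat decomposition. Any two flags
have a common adapted basis. Also, the stabilizer of $\sF$ acts transitively on the
flags in position $\sigma$, and there are $q^{\binom n2-\inv(\sigma)}$ of them, where
$\inv$ counts inversions. Removing an adjacent inversion raises at least one height
by $2$, so
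\begin{equation}\label{eq:inv}
 \inv(\sigma)\le\tfrac12\sum_{a,k}\bigl(\bar h(a,k)-h(a,k)\bigr).
\end{equation}

A \emph{step at level $k$} replaces $\sG_k$ by one of the $q+1$ subspaces of dimension
$k$ between $\sG_{k-1}$ and $\sG_{k+1}$.

\begin{lemma}\label{lem:mark}
Exactly one of the $q+1$ steps at level $k$ updates the heights of all colors by the
\emph{backward rule}
\begin{equation}\label{eq:bwd}
 h(a,k)\ \mapsto\ \max\bigl(h(a,k-1),h(a,k+1)\bigr)-1 .
\end{equation}
The other $q$ steps update them by the forward rule \eqref{eq:fwd}. The former step
puts $\sigma(k),\sigma(k+1)$ in decreasing order, and the others put them in
increasing order.
\end{lemma}

\begin{proof}
Let $P_a$ be the image of $\sF_a\cap\sG_{k+1}$ in the plane $\sG_{k+1}/\sG_{k-1}$. As
$a$ increases, $P_a$ grows from $0$ to the whole plane, by at most one dimension at a
time. So exactly one line $P$ occurs among the $P_a$. For a new subspace $W$,
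\[
 \dim(\sF_a\cap W)=\dim(\sF_a\cap\sG_{k-1})+\dim\bigl(P_a\cap(W/\sG_{k-1})\bigr).
\]
If $P_a\ne P$, the two neighboring heights differ by $2$ and the two rules agree. If
$P_a=P$, the neighboring heights are equal, and the new height is the lower of its two
possible values exactly when $W/\sG_{k-1}=P$. The statement about $\sigma$ is a
restatement.
\end{proof}

We say that this exceptional step is \emph{$\sF$-marked}. Both rules are monotone in
$h$, and the backward rule gives the smaller result.

For $X\in U_n$, let $\sG(X)_k$ be the span of the first $k$ rows of $X$. Put
$\sF^0=\sG(I)$, and let $\sE_k$ be the span of the last $k$ coordinate vectors. The map
$X\mapsto\sG(X)$ is a bijection from $U_n$ onto the flags opposite to $\sE$, and we
identify these two sets.

A \emph{free} step is uniform among all $q+1$ choices. A \emph{tame} step is uniform
among the $q$ choices that are not $\sE$-marked. From a flag opposite to $\sE$, the
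$\sE$-marked step is the only one that destroys oppositeness. Hence \emph{the matrix
walk starts at $\sF^0$ and makes a tame step at every ring.} We extend its clocks
independently to all of $\Z$.

\subsection{The lower bound}

In the rest of this section, heights and positions are relative to $\sF^0$.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $r=\lceil2\log_2n\rceil$, and let $\mathcal A$ be the set of $X\in U_n$ with
$h(a,n-a)\ge n-2r$ for all $a$. We have
$n-h(a,n-a)=2\dim(\sF^0_a\cap\sG(X)_{n-a})$. If $n-a\le a$, this dimension is the
corank of the top right $(n-a)\times(n-a)$ block of $X$. Otherwise, multiplying by
$X^{-1}$ shows that it is the corank of the top right $a\times a$ block of $X^{-1}$.
For uniform $X$ the relevant block is a uniform square matrix, whose kernel has
expected size at most $2$. So $\mathcal A$ has uniform measure at least
$1-2nq^{-r}\ge1-2/n$.

A ring with coefficient $0$ does not change $X_t$. Construct $D$ from the remaining
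rings, which have rate $1-1/q$. By Lemma \ref{lem:mark} and monotonicity, the heights
of $X_t$ satisfy $h(a,k)\le D(a,0;k,t)$. Corollary \ref{cor:shift} now gives
\[
 d_n(t)\ge\Prob\bigl(T_{n-2r}>(1-1/q)t\bigr)-2/n ,
\]
and both claims follow from the limit in Theorem \ref{thm:BGR}.
\end{proof}

\subsection{Saturation of the heights}

From now on we assume that $q\ge n^{2/3}$, and we put $K=\lceil\ell^4(1+n/q)\rceil$.

\begin{proposition}\label{prop:sat}
Let $n\le t\le3n$. With probability at least
$\Prob(T_{n+2K}\le(1-1/q)t)-o(1)$, the position $\sigma$ of $X_{t+K\ell^2}$ satisfies
$\inv(\sigma)\le\ell n/q$.
\end{proposition}

\begin{proof}
At each ring, at most one of the $q$ coefficients produces an $\sF^0$-marked step. Call
the ring \emph{backward} if this coefficient is drawn, and \emph{forward} otherwise; if
there is no such coefficient, let $0$ play its role. Rings are then backward
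independently, with probability $1/q$.

Let $h_s(a,k)$ start from $|k-a|$ and evolve at the levels $1,\dots,n-1$ by
\eqref{eq:fwd} at forward rings and by \eqref{eq:bwd} at backward rings. The heights of
$X_s$ are at least $h_s$, so by \eqref{eq:inv} it suffices to bound $\sum(\bar h-h_s)$.
Construct $D$ from the forward rings. By Corollary \ref{cor:shift}, the event
\[
 \mathcal E=\Bigl\{\min_aD(a,0;n-a,t)\ge n+2K\Bigr\}
\]
has probability $\Prob(T_{n+2K}\le(1-1/q)t)$.

Suppose first that $q>n^3$. With probability $1-o(1)$ there is no backward ring at the
levels $1,\dots,n-1$ before time $4n$. Then $h_t(a,n-a)$ is the least number of steps of
a path that may rest at $0$ and $n$. A path that visits $0$ or $n$ makes at least $n$
steps. So on $\mathcal E$ we have $h_t(a,n-a)=n$ for all $a$, which forces
$h_t=\bar h$. We may therefore assume that $q\le n^3$.

\smallskip
\emph{Step 1: a potential.} Call $(a,k)$ \emph{unsaturated} if $h_s(a,k)<\bar h(a,k)$.
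For each color, $\bar h-h_s$ is nondecreasing up to the \emph{apex} $k=n-a$ and
nonincreasing after it. So the unsaturated levels form an interval, which is empty or
contains the apex. In particular, $h_s(a,\cdot)$ has at most two saturated local maxima.
Let $N_s(a)$ count the backward rings up to time $s$ that hit such a maximum. It is
dominated by a Poisson variable of mean $2s/q$, so w.o.p.\ $N_t(a)\le K/4$ for all $a$.

For $s\le t^*:=t-2K\ell$, assign to each unsaturated $(a,k)$ the \emph{value}
\[
 h_s(a,k)+D(k,s;n-a,t)-n+2N_s(a),
\]
which is an even integer. Let $H_s$ be the minimum of $2K$ and all these values. On
$\mathcal E$ we have $H_0=2K$.

A forward ring at $i$ does not decrease $H$. Indeed, only the values at level $i$ can
change. If $(a,i)$ is unsaturated after the ring, then $h_s(a,i)=h_{s-}(a,j)+1$ for a
neighbor $j$. This neighbor is unsaturated, and its value is no larger than the new
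value of $(a,i)$, because $D$ is $1$-Lipschitz.

Now consider a backward ring at $i$, and assume that the forward rings are regular. The
ring affects only the colors that have a local maximum at $i$. If this maximum is
saturated, then $N(a)$ increases and $(a,i)$ acquires a value. If $i$ is not the apex,
this value is at least the old value of the unsaturated neighbor of $i$. If $i$ is the
apex, it is at least $D(i,s;i,t)$, which is at least $2K$ by (R1). In neither case does
$H$ decrease.

Thus $H$ can decrease only if $i$ is \emph{critical}, meaning that for some color
$(a,i)$ is an unsaturated local maximum whose value equals $H$. It then decreases by
at most $2$.

\smallskip
\emph{Step 2: there are few critical levels.} Fix $s\le t^*$ and condition on the rings
up to time $s$. Then $H_s=H(\omega)$ is a function of the later forward rings $\omega$.
For neighbors $i,j$ with $1\le i\le n-1$, and for $1\le r\le3\ell$, let $\iota_{ijr}$ act
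on $\omega$ as follows. It takes the first $r$ rings after time $s$ with site in
$\{i,j\}$, and moves each of them to the other site. This is a measure-preserving
involution.

Suppose that the forward rings are regular and that $i$ is critical, with color $a$. An
optimal lazy path from $(i,s)$ to $(n-a,t)$ first steps to a neighbor $j$, at the time
$u$ of the first ring at $i$. The pair $(a,j)$ is unsaturated, and
$h_s(a,j)=h_s(a,i)-1$. Let $r\le3\ell$ be the number of rings at $j$ during $(s,u)$. If
$r=0$, the path could start at $j$ and save a step, which would give a value below $H$.
So $r\ge1$. In $\iota_{ijr}\omega$ the path can start at $j$, and hence
$H(\iota_{ijr}\omega)<H(\omega)$.

Since $\iota_{ijr}$ is a measure-preserving involution,
\[
 \E\,\#\{(i,j,r):H(\iota_{ijr}\omega)<H(\omega)\}
 =\E\,\#\{(i,j,r):H(\omega)<H(\iota_{ijr}\omega)\}.
\]
If the set on the right is nonempty, then $H(\omega)<2K$. Fix a lazy path that attains
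$H(\omega)$. For each triple in the set, this path must meet $\{i,j\}$ at one of the
exchanged rings. When the rings are regular, these occur before time $s+3\ell^2$, and by
then the path has moved by at most $30\ell^2$. So the right side is at most $C\ell^3$,
the irregular configurations contributing $o(1)$.

Backward rings arrive at rate $1/q$ at each level, independently of the forward rings.
Hence, on the event that the forward rings are regular, the expected number of
decreases of $H$ is at most $C\ell^3n/q$. With probability $1-o(1)$ there are at most
$K/4$ of them.

\smallskip
\emph{Step 3: localization.} On $\mathcal E$, outside an event of probability $o(1)$,
every unsaturated pair at time $t^*$ therefore satisfies
\[
 h_{t^*}(a,k)+D(k,t^*;n-a,t)\ge n+K .
\]
Put $R_0=20K\ell$. If $|k-(n-a)|>R_0$, then by (R2) the lazy path that always steps
toward the apex does not reach it before time $t$. So $D(k,t^*;n-a,t)=|k-(n-a)|$, and
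the left side above is at most $n$. It follows that all unsaturated pairs lie within
distance $R_0$ of the apex. They thus satisfy $h_{t^*}\ge n-2R_0-2$. This last property
depends only on $h_{t^*}$, and we condition on any $h_{t^*}$ that has it.

\smallskip
\emph{Step 4: relaxation.} We finish with the discrete Hopf--Cole transform, as in
\cite{LL}. Fix $a$, let $\beta=\sqrt{q-1}$, and put
\[
 u_s(k)=\E\,\beta^{\,n-h_s(a,k)}-\beta^{\,n-\bar h(a,k)}\ \ge0 .
\]
After a ring at $k$, the conditional mean of $\beta^{-h(k)}$ equals
$(\beta^{-h(k-1)}+\beta^{-h(k+1)})/(\beta+\beta^{-1})$, whether or not the two neighbors
are equal. Hence $u_s(0)=u_s(n)=0$ and
\[
 \partial_su_s(k)\le\frac{u_s(k-1)+u_s(k+1)}{\beta+\beta^{-1}}-u_s(k)
 +\mathbf 1_{k=n-a}.
\]
The sum $\Sigma_s=\sum_ku_s(k)$ thus satisfies $\Sigma_s'\le1-\Sigma_s/2$, with
$\Sigma_{t^*}\le n\beta^{2R_0+2}$. Since $q\le n^3$, we get $\Sigma_{t+K\ell^2}\le3$.
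Finally, $u_s(k)\ge\frac12(q-2)\,\E[\bar h(a,k)-h_s(a,k)]$. Summing over the colors, the
right side of \eqref{eq:inv} has mean at most $3n/(q-2)$. Markov's inequality completes
the proof.
\end{proof}

\section{Comparison with the free walk}

Knowing the ranks is not enough: we must also show that $X_t$ is spread out among the
matrices with these ranks. That is the content of the next statement.

\begin{proposition}\label{prop:free}
Let $t\le4n$. The law of $X_t$ is within total variation distance $\epsilon+o(1)$ of a
probability measure $\nu$ on flags such that
\[
 \nu(\sG)\le e^{M}\,q^{\inv(\sigma)-\binom n2}
\]
for every flag $\sG$, where $\sigma$ is its position relative to $\sF^0$. Here
$\epsilon\lesssim nq^{-3/2}$ and $M\lesssim n/q$.
\end{proposition}

The proof is a replacement argument in the spirit of Lindeberg. Throughout this section
$D$ is constructed from all the rings, and we put
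\[
 L=\ell^{10},\qquad\tau=L^3,\qquad R=40\tau,\qquad p=\frac1{q+1}.
\]

\subsection{Barriers}

We say that there is a \emph{barrier} at $(k,s)$ if, for some $a,b\in[k-\tau,k+\tau]$,
the function
\[
 f(x)=D(a,s-\tau;x,s)+D(x,s;b,s+\tau)
\]
satisfies $f(k)\ge\max(f(k-L),f(k+L))+4\sqrt L$.

\begin{lemma}\label{lem:barrier}
For each $(k,s)$ there is a barrier at $(k,s)$ w.o.p.
\end{lemma}

We use two known facts about TASEP. The first follows from Johansson's identity with
the Laguerre ensemble \cite{J} and the tail bounds of \cite[Theorem 2]{LR}. For
$|x|\le3\tau/4$,
\begin{equation}\label{eq:tail}
 \Prob\Bigl(\Bigl|D(0,0;x,\tau)-\frac{\tau^2+x^2}{2\tau}\Bigr|>\tau^{3/5}\Bigr)
 \le Ce^{-\tau^{1/4}}.
\end{equation}

The second is due to Ferrari and Martin \cite{FM}. Take independent Bernoulli
configurations $\zeta_1,\dots,\zeta_m$ on $\Z$ with strictly increasing densities. Let
$\xi_i$ be the output obtained by feeding $\zeta_i$, as arrivals, through stationary
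queues in series with service processes $\zeta_{i+1},\dots,\zeta_m$. Then
$(\xi_1,\dots,\xi_m)$ is stationary for $m$ copies of TASEP driven by the same clocks.
By Burke's theorem, the output of each of these queues is Bernoulli with the density of
its input. The direction of queueing time will not matter below.

\begin{proof}[Proof of Lemma \ref{lem:barrier}]
We may take $k=0$. For $1\le i\le\ell$, put $\rho_i=\frac14+\frac i{2\ell}$ and
$a_i=-\lfloor(1-2\rho_i)\tau\rfloor$. Let $\eta_i$ be the configuration at time $s$ of the
TASEP started from $(-\infty,a_i]$ at time $s-\tau$. Write $\eta(I)$ for the number of
particles of $\eta$ in $I$. We will construct independent events $\mathcal I_i$, each of
probability at least $c$, such that w.o.p.\ $\mathcal I_i$ implies
\begin{equation}\label{eq:tilt}
 \eta_i(-L,0]\le\rho_iL-\sqrt L,\qquad\eta_i(0,L]\ge\rho_iL+\sqrt L .
\end{equation}

With the same clocks, run the stationary family $\xi_i^\pm$ with the $2\ell$ densities
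$\rho_i\pm L^{-1/2}$. We first sandwich $\eta_i$ between $\xi_i^-$ and $\xi_i^+$, by a
comparison of the kind used in \cite{CaP}. Initially, every site with $\eta_i>\xi_i^-$
lies to the left of every site with $\eta_i<\xi_i^-$. Nearest-neighbor dynamics
preserves this property. By \eqref{eq:tail}, w.o.p.\ the average density of $\eta_i$ on
$(L,L+L^{5/2}]$ is $\rho_i-(\frac14+o(1))L^{-1/2}$. So on this interval $\eta_i$ has more
particles than $\xi_i^-$, w.o.p., and therefore $\eta_i\ge\xi_i^-$ on $[-L,L]$. The
symmetric argument gives $\eta_i\le\xi_i^+$ on $[-L,L]$.

Represent the stationary family at time $s$ by independent configurations
$\zeta_i^\pm$. Let $\zeta_i^\circ$ be the output of the queue with arrivals $\zeta_i^-$
and services $\zeta_i^+$. In every subsequent queue, the service density exceeds the
arrival density by at least $1/(4\ell)$. Such a queue has length at most $C\ell^2$
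throughout $[-L,L]$, w.o.p. There are at most $2\ell$ queues in series. So on
subintervals of $[-L,L]$, the counts of $\xi_i^+$ and $\xi_i^-$ differ from those of
$\zeta_i^+$ and $\zeta_i^\circ$, respectively, by $O(\ell^3)=o(\sqrt L)$.

Let $\mathcal I_i$ be the event that $\zeta_i^+(-L,0]\le\rho_iL-2\sqrt L$ and
\[
 \bigl|\zeta_i^\pm(0,x]-x(\rho_i+6L^{-1/2})\bigr|\le\sqrt L
 \qquad\text{for }0\le x\le L\text{ and both signs}.
\]
These events are independent, and they have probability at least $c$ by Donsker's
theorem. Split $(0,L]$ at the last unused service, if there is one. The number of
departures is at least the number of arrivals in the earlier part plus the number of
services in the later part. So $\mathcal I_i$ implies
$\zeta_i^\circ(0,L]\ge\rho_iL+3\sqrt L$, and \eqref{eq:tilt} follows.

By time reversal, $x\mapsto D(x,s;-a_i,s+\tau)$ is the height function of a TASEP
configuration $\eta_i'$, and the family $(\eta_i')$ is independent of $(\eta_i)$. The same
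construction applies to it, with $1-\rho_i$ in place of $\rho_i$. With probability at
least $1-(1-c^2)^\ell$, the events of both constructions occur for some common $i$. For
$a=a_i$ and $b=-a_i$ we have $f(x)-f(x-1)=2(1-\eta_i(x)-\eta_i'(x))$. The two versions of
\eqref{eq:tilt} then give the barrier.
\end{proof}

\subsection{Boxes}

For the rest of this section we condition on the clocks. We assume that they are
regular and that there is a barrier at every integer point of $[1,n]\times[\tau,4n]$.
This holds w.o.p.

For a set $S$ of rings, the \emph{$S$-walk} starts at $\sF^0$, makes a tame step at each
ring in $S$, and makes a free step at every other ring. Only rings in
$[1,n-1]\times(0,t]$ are used. Steps at levels that differ by at least $2$ commute.

Call a ring $e$ \emph{central} if its level $k$ satisfies $R<k<n-R$ and its time lies in
$(s,s+1]$ for an integer $s\in[\tau,t-\tau]$. Consider sequences of rings in the slab
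$(s-\tau,s+\tau]$ whose times increase and whose consecutive levels differ by at most
$1$. The \emph{box} of $e$ consists of those rings of the slab for which every such
sequence ending at the ring stays in $[k-R,k+R]$. The steps in the box can be performed
before all other steps of the slab. By (R2), the box contains every ring of the slab
within distance $19\tau$ of $k$. It has $m\lesssim1$ rings in total; in particular,
$m\le\sqrt q$.

Let $\sF$ be the flag when the box is entered. The steps in the box take place in
\[
 V=\sF_{k+R+1}/\sF_{k-R-1},\qquad N:=\dim V=2R+2 .
\]
We regard all flags as flags in $V$, keeping the original numbering of the levels. The
flag $\sE$ induces a flag in $V$ with the same marked steps, which we again denote by
$\sE$. Let $\sigma_0$ be the position of $\sF$ relative to $\sE$ in $V$.

A $j$-dimensional subspace of $V$ is \emph{invalid} if it meets the member of $\sE$ of
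dimension $N-j$ nontrivially. For a ring $e'$, let $W_{e'}$ be the subspace chosen at
$e'$. By \eqref{eq:bwd},
\begin{equation}\label{eq:invalid}
 \text{if the step at $e'$ is $\sE$-marked, then $W_{e'}$ is invalid.}
\end{equation}

\begin{lemma}\label{lem:start}
For every $S$, and after any reordering of commuting steps, the $S$-walk enters a given
box with $\Prob(\inv(\sigma_0)\ge i)\lesssim q^{-i}$ for $i=1,2$.
\end{lemma}

\begin{proof}
The permutation $\sigma_0$ records the relative order of $N$ consecutive entries of the
position $\sigma$ of $\sF$ relative to $\sE$ in $\Fq^n$. Call a level $j$ bad if $\sigma$
does not preserve $\{1,\dots,j\}$, or equivalently if $h(n-j,j)<n$ for the heights
relative to $\sE$. If $\inv(\sigma_0)\ge i$, then at least $i$ levels in $[k-R,k+R]$ are
bad.

The walk starts from maximal heights. By Lemma \ref{lem:mark}, its heights
stochastically dominate those of the free walk started from a uniform flag, which is
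stationary. So it suffices to consider a uniform flag. For such a flag, the variables
$c_x=\#\{y>x:\sigma(y)<\sigma(x)\}$ are independent, with $\Prob(c_x\ge r)\le q^{-r}$.
Level $j$ is bad exactly when $c_x>j-x$ for some $x\le j$. Hence a given level is bad
with probability at most $C/q$, and two given levels with probability at most $C/q^2$.
\end{proof}

\subsection{Freeing one ring}

Fix a central ring $e$ and the flags $\sF,\sE$. Let $\bP$ be the law of the trajectory
in the box when all its steps are free. This law is uniform on the $(q+1)^m$
trajectories. Under $\bP$, the steps are $\sE$-marked independently, with probability
$p$. The same is true of the marks relative to $\sF$, and of the marks relative to any
intermediate flag, for the steps that come after it.

Let $\sF'$ be the final flag. Choose a uniformly random basis adapted to both $\sF$ and
$\sF'$, and let $\mathbb T\cong(\Fq^*)^N$ be the group of invertible maps that are diagonal
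in this basis. It acts on the trajectories from $\sF$ to $\sF'$. Let $\cO$ consist of
$\sF'$, $\mathbb T$, and the $\mathbb T$-orbit of the trajectory. Given $\cO$, the
trajectory is uniform on this orbit.

Call a ring \emph{near} if it is within one level and time $2\ell$ of $e$, and put
\[
 \pi_{e'}=\bP(W_{e'}\text{ is invalid}\mid\cO).
\]
The next lemma shows that $\cO$ reveals almost nothing about the validity of near
subspaces.

\begin{lemma}\label{lem:torus}
Suppose that $\inv(\sigma_0)\le1$. For each near ring $e'$ there is a number
$p_{e'}=p+O(q^{-2})$ such that $\bE(\pi_{e'}-p_{e'})^2\le Cq^{-8}$.
\end{lemma}

\begin{proof}
\emph{Step 1: the subspace does not split.} Take $a,b,f$ from the barrier at $(k,s)$.
Put $A=\sF_a$ and $B=\sF'_b$, and let $A'$ be the span of the basis vectors outside $A$.
For a subspace $W$, define
\[
 \lambda(W)=\dim W-\dim(W\cap A)-\dim(W\cap A').
\]
We claim that $\lambda(W_{e'})\ge16$ with probability at least $1-2q^{-9}$.

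Let $\sG$ be the flag at time $s$. With probability at least
$1-2(mp)^{19}\ge1-2q^{-9}$, at most $18$ steps are $\sF$-marked and at most $18$ of the
steps after time $s$ are $\sG$-marked. Assume this.

Let $x^*$ minimize $f$, so that $f(x^*)=D(a,s-\tau;b,s+\tau)$. By (R1), this number is at
most $14\tau$, as are the two terms of $f(x)$ for $x=k,k\pm L$. Paths with so few steps
that start at $a$ or end at $b$ stay within $15\tau$ of $k$, where the box contains all
rings. So in the absence of marks, the corresponding heights in the box equal these
values of $D$. Each mark changes the heights by at most $2$. Therefore
\[
 g(W):=\tfrac12\bigl(\delta(A,W)+\delta(W,B)-\delta(A,B)\bigr)
\]
satisfies $g(\sG_x)=\frac12(f(x)-f(x^*))+O(1)$ for $x\in\{k,k\pm L,x^*\}$.

Direct substitution gives $g=g_1+g_2+g_3$, where
\begin{align*}
 g_1(W)&=\dim W-\dim(W\cap(A+B)),\\
 g_2(W)&=\dim(A\cap B)-\dim(W\cap A\cap B),\\
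 g_3(W)&=\dim(W\cap(A+B))+\dim(W\cap A\cap B)-\dim(W\cap A)-\dim(W\cap B).
\end{align*}
All three are nonnegative. Moreover, $g_1$ is increasing in $W$ and $g_2$ is decreasing.
If $x^*\le k$, then $g_2(\sG_k)\le g(\sG_{x^*})=O(1)$ and $g_1(\sG_k)\le g(\sG_{k+L})$. If
$x^*\ge k$, then $g_1(\sG_k)=O(1)$ and $g_2(\sG_k)\le g(\sG_{k-L})$. In both cases the
barrier gives $g_3(\sG_k)\ge2\sqrt L-O(1)$.

Since $A,A',B$ are coordinate subspaces, every $W$ satisfies
\begin{align*}
 \dim(W\cap(A+B))&\le\lambda(W)+\dim(W\cap A)+\dim(W\cap A'\cap B),\\
 \dim(W\cap B)&\ge\dim(W\cap A\cap B)+\dim(W\cap A'\cap B).
\end{align*}
Hence $\lambda\ge g_3$. Finally, $\lambda$ is $3$-Lipschitz with respect to $\delta$, and
$\delta(W_{e'},\sG_k)\le C\ell$ by (R1). As $\sqrt L=\ell^5$, the claim follows.

\smallskip
\emph{Step 2: the torus moves it.} Suppose that $\lambda(W)\ge16$. For uniform
$\theta\in\mathbb T$, let $r=\dim W-\dim(W\cap\theta W)$. We claim that $r\ge8$ with
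probability at least $1-Cq^{-9}$.

Let $P$ be the projection onto $A$ along $A'$. The map $W\to V/W$ induced by $P$ has rank
$\lambda(W)$. So there are $w_1,\dots,w_{16}\in W$ and functionals
$\phi_1,\dots,\phi_{16}$ vanishing on $W$ such that $(\phi_i(Pw_j))$ is the identity
matrix. By the Cauchy--Binet formula, there is a set $J$ of $16$ coordinates on which
both $(w_j)$ and $(\phi_i)$ have a nonzero minor.

Condition on the entries $\theta_x$ with $x\notin J$. Up to fixed invertible factors on
the left and right, the matrix $(\phi_i(\theta w_j))$ is the sum of a fixed matrix and
$\operatorname{diag}(\theta_x)_{x\in J}$. Reveal the diagonal entries one at a time. At
each stage the corank of the leading principal submatrix increases by at most one, and
it increases for at most one value of the new entry. So the final corank is at least $9$
with probability at most $\binom{16}{9}(q-1)^{-9}$. Since $r$ is at least the rank of
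$(\phi_i(\theta w_j))$, the claim follows.

\smallskip
\emph{Step 3: averaging over $\sE$.} Let $j=\dim W_{e'}$, and temporarily take $\sE$ to be
an independent uniform flag in $V$. Let $p_{e'}$ be the probability that a fixed
$j$-dimensional subspace is invalid. Up to an error $O(q^{-R})$, we may realize the
relevant member of $\sE$ as the kernel of a uniform linear map $Z:V\to\Fq^j$. Then $W$ is
valid exactly when $Z|_W$ is invertible, so $p_{e'}=p+O(q^{-2})$.

Let $W,W'$ have dimension $j$, with $\dim(W\cap W')=j-r$. The map $Z$ is injective on
$W\cap W'$ with probability at least $1-2q^{-r-1}$. If it is not, both subspaces are
invalid. If it is, they are valid independently, each with probability
$\prod_{i=1}^r(1-q^{-i})$. So the two events of invalidity have covariance at most
$2q^{-r-1}+O(q^{-R})$.

The average of $\bE(\pi_{e'}-p_{e'})^2$ over $\sE$ is the expectation of this covariance
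for the pair $W_{e'},\theta W_{e'}$. By Steps 1 and 2, it is at most $Cq^{-9}$. Our whole
construction commutes with $GL(V)$, so $\bE(\pi_{e'}-p_{e'})^2$ depends on $\sE$ only
through $\sigma_0$. For uniform $\sE$, each position with at most one inversion has
probability at least $1/(2q)$. The lemma follows.
\end{proof}

We now allow some of the other steps to be tame. Let $S$ be any set of rings with
$e\notin S$, and let $\mathcal N$ be the event that no ring of $S$ in the box is
$\sE$-marked. From here on, ``marked'' means $\sE$-marked. Define
\[
 \kappa_0=\bP(\cO\in\cdot\mid\mathcal N,\ e\text{ unmarked}),\qquad
 \kappa_1=\bP(\cO\in\cdot\mid\mathcal N,\ e\text{ marked}),
\]
and $\kappa=(1-p)\kappa_0+p\kappa_1$. Since the marks are independent, $\kappa$ is the law
of $\cO$ for the $S$-walk, and $\kappa_0$ is its law for the $(S\cup\{e\})$-walk.

\begin{lemma}\label{lem:one}
The relative entropy of $\kappa_0$ with respect to $\kappa$ satisfies
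\[
 \operatorname{Ent}(\kappa_0\mid\kappa)\lesssim q^{-3+\min(\inv(\sigma_0),2)}.
\]
\end{lemma}

\begin{proof}
The relative entropy is at most
\[
 \chi^2:=\sum\frac{(\kappa_0-\kappa)^2}{\kappa}
 =p^2\sum\frac{(\kappa_0-\kappa_1)^2}{\kappa}\le2p .
\]
This settles the case $\inv(\sigma_0)\ge2$. For $\Lambda\ge2$, split the sum according to
whether $\kappa_1\le\Lambda\kappa_0$. Using $\kappa\ge\kappa_0/2$ on the first part and
$\kappa\ge p\kappa_1$ on the second, we get
\begin{equation}\label{eq:split}
 \chi^2\le2\Lambda p^2\|\kappa_0-\kappa_1\|_1+p\,\kappa_1(\kappa_1>\Lambda\kappa_0).
\end{equation}

Assume that $\inv(\sigma_0)\le1$. We first examine when the converse of
\eqref{eq:invalid} fails. Call $e'$ \emph{forced} if it is unmarked but $W_{e'}$ is
invalid. Call each marked ring a \emph{defect}. If $\sigma_0$ is the adjacent
transposition $s_j$, count it as one more defect, at level $j$ and at the initial time.

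Suppose that there are at most two defects. By Lemma \ref{lem:mark}, the position
relative to $\sE$ never has more than two inversions. A ring at level $j$ can then be
forced only if the current position is $s_js_{j'}$, with $j'=j\pm1$. This requires a
defect at level $j$, followed by a defect at level $j'$ before the next ring at $j$. The
forced ring must come before the next ring at $j'$. So if either a defect or the forced
ring is $e$, then (R1) shows that all three lie within one level and time $2\ell$ of
each other. We draw two conclusions.
\begin{itemize}
\item[(i)] If the box has at most one marked ring, then $e$ is not forced, because it
occurs long after the initial time.
\item[(ii)] If $\sigma_0$ is the identity, $e$ is marked, and at most one other ring is
marked, then every forced ring is near.
\end{itemize}

Let $\pi=\bP(e\text{ is marked}\mid\cO)$. By \eqref{eq:invalid} and (i), we have
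$\pi\le\pi_e$ and $\bE(\pi_e-\pi)\le(mp)^2$. Together with Lemma \ref{lem:torus}, this
gives $\bE|\pi-p|\lesssim p^2$. Without the conditioning on $\mathcal N$, the distance
$\|\kappa_0-\kappa_1\|_1$ would equal $\bE|\pi-p|/(p(1-p))$. That conditioning changes
each measure by at most $2mp$. Hence
\begin{equation}\label{eq:first}
 \|\kappa_0-\kappa_1\|_1\lesssim p .
\end{equation}
Since $\kappa_1(\kappa_1>2\kappa_0)\le2\|\kappa_0-\kappa_1\|_1$, the bound
\eqref{eq:split} with $\Lambda=2$ gives $\chi^2\lesssim p^2$. This settles the case
$\inv(\sigma_0)=1$.

Finally, let $\sigma_0$ be the identity. Call $\cO$ \emph{good} if $\pi_{e'}\le2p$ for all
near rings $e'$, and at least half of the trajectories in the orbit have no mark in
$S\cup\{e\}$. For good $\cO$,
\[
 \kappa_1(\cO)\le\frac{\pi\,\bP(\cO)}{p\,\bP(\mathcal N)}\le4\bP(\cO)\le8\kappa_0(\cO).
\]
By \eqref{eq:split} with $\Lambda=8$ and \eqref{eq:first}, it remains to show that
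$\kappa_1(\cO\text{ is not good})\lesssim p^2$.

Sample a trajectory conditioned on $\mathcal N$ and on $e$ being marked. Its law is at
most $(2/p)\bP$. So by Lemma \ref{lem:torus} and Chebyshev's inequality, the first
condition fails with probability $\lesssim q^{-5}$. The probability that two or more
other rings are marked is at most $(mp)^2$. Suppose that neither event occurs, and let
$e'\in S\cup\{e\}$ be a ring of the box. By (ii), either $W_{e'}$ is valid or $e'$ is near.
In the latter case $\pi_{e'}<1$. In both cases $\theta W_{e'}$ is valid for some
$\theta\in\mathbb T$.

The validity of $\theta W_{e'}$ is the nonvanishing of a polynomial in $\theta$ of degree
at most $N$, and we have just seen that this polynomial is not zero. By the
Schwartz--Zippel lemma, all these subspaces are valid simultaneously for a fraction at
least $1-mN/(q-1)\ge\frac12$ of the $\theta$. By \eqref{eq:invalid}, the corresponding
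trajectories have no mark in $S\cup\{e\}$. So $\cO$ is good.
\end{proof}

\subsection{Freeing all central rings}

\begin{proof}[Proof of Proposition \ref{prop:free}]
Divide the central rings into classes according to three data: the level $k$ modulo
$2R+4$, the integer $s$ modulo $2\tau$, and the order of the ring among those at level
$k$ during $(s,s+1]$. By (R1), the number of classes is $\lesssim1$.

Fix a class $\mathcal C$. The slabs of two of its rings are equal or disjoint, and boxes
in a common slab use levels at distance at least $2$. So we can reorder commuting steps
in such a way that each box is traversed without interruption. Each box contains exactly
one ring of $\mathcal C$.

Let $S$ be disjoint from $\mathcal C$, and compare the $(S\cup\mathcal C)$-walk with the
$S$-walk. Their transition kernels differ only across these boxes, and the final flag of
a box is a function of $\cO$. By the chain rule for relative entropy, together with
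Lemmas \ref{lem:start} and \ref{lem:one}, the relative entropy of their laws at time $t$
is
\[
 \lesssim|\mathcal C|\,\bigl(q^{-3}+q^{-1}\cdot q^{-2}+q^{-2}\cdot q^{-1}\bigr)
 \lesssim n^2q^{-3}.
\]
By Pinsker's inequality, their total variation distance is $\lesssim nq^{-3/2}$.

Let $S_0$ be the set of rings that are not central. Adding the classes one at a time, we
find that the matrix walk is within distance $\lesssim nq^{-3/2}$ of the $S_0$-walk.

The law of the $S_0$-walk is at most $(1+1/q)^{|S_0|}$ times that of the completely free
walk, and $|S_0|\lesssim n$. The law of the free walk is invariant under the stabilizer
of $\sF^0$. It therefore gives mass at most $q^{\inv(\sigma)-\binom n2}$ to each flag in
position $\sigma$. This proves the statement conditionally on the clocks, provided that
they are regular and have all the barriers. We obtain $\nu$ by averaging over such
clocks.
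\end{proof}

\section{Proof of Theorem \ref{thm:main}}

The last ingredient is a lower bound on the spectral gap. Sharp bounds on the gap go back
to Stong \cite{St}. For large $q$, the following standard argument with pairs of
projections is enough; cf.\ \cite{FNW}.

\begin{lemma}\label{lem:gap}
The spectral gap of the matrix walk is at least $1-2q^{-1/2}$.
\end{lemma}

\begin{proof}
The generator is $-\Delta$, where $\Delta=\sum_k\Delta_k$ and $I-\Delta_k$ is the
orthogonal projection that averages over the row operations at level $k$. If
$|j-k|\ge2$, then $\Delta_j$ and $\Delta_k$ commute, so $\Delta_j\Delta_k\ge0$.

The operations at levels $k$ and $k+1$ generate a Heisenberg group. In its
one-dimensional representations the two averages commute. In its $q$-dimensional
irreducible representations they project onto two unit vectors whose inner product has
modulus $q^{-1/2}$. So the nonzero eigenvalues of $\Delta_k+\Delta_{k+1}$ are at least
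$1-q^{-1/2}$. This means that
\[
 \Delta_k\Delta_{k+1}+\Delta_{k+1}\Delta_k\ge-q^{-1/2}(\Delta_k+\Delta_{k+1}).
\]
Summing over $k$ gives $\Delta^2\ge(1-2q^{-1/2})\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The lower bound is Theorem \ref{thm:lower}. For the upper bound, choose $\alpha$ so large
that each of the finitely many quantities $\lesssim1+n/q$ below is $o(n^{1/3})$, and that
$\epsilon=o(1)$ in Proposition \ref{prop:free}.

Fix $y<x$. Put $t=2n+2^{1/3}n^{1/3}y$ and $t_1=t+K\ell^2$. Let $\mu$ be the law of
$X_{t_1}$, let $\nu$ be the measure given by Proposition \ref{prop:free} at time $t_1$,
and put
\[
 \mu_1(\sG)=\min\bigl(\mu(\sG),\nu(\sG)\bigr)\,\mathbf 1\{\inv(\sigma)\le\ell n/q\},
\]
where $\sigma$ is the position of $\sG$ relative to $\sF^0$. This is a measure on $U_n$
with $\mu_1\le\mu$. By Propositions \ref{prop:sat} and \ref{prop:free} and Theorem
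\ref{thm:BGR}, its total mass satisfies
\[
 |\mu_1|\ge\Prob\bigl(T_{n+2K}\le(1-1/q)t\bigr)-o(1)=F_1(y)-o(1).
\]
Since $|U_n|=q^{\binom n2}$, the density of $\mu_1$ with respect to the uniform measure is
at most $e^{M_1}$, where
\[
 M_1=M+\ell n\,\frac{\log q}q\lesssim1+\frac nq .
\]

Run the walk for a further time $s=M_1+\ell$. By Lemma \ref{lem:gap}, the evolved density
of $\mu_1$ is within $e^{M_1/2}e^{-s/2}=o(1)$ of the constant $|\mu_1|$ in $L^2$, and hence
also in $L^1$. The remainder $\mu-\mu_1$ has mass $1-|\mu_1|$. Therefore
\[
 d_n(t_1+s)\le1-F_1(y)+o(1).
\]
We have $t_1+s-t=o(n^{1/3})$, and $d_n$ is nonincreasing. So the upper limit of
$d_n(2n+2^{1/3}n^{1/3}x)$ is at most $1-F_1(y)$. Letting $y\uparrow x$ proves
\eqref{eq:main}.
\end{proof}

\begin{remark}
The threshold $q=n^{2/3}$ arises twice, for unrelated reasons. Degenerate steps delay the
heights by a time of order $n/q$, which must be small compared with the window $n^{1/3}$.
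The total relative entropy $n^2/q^3$ of the replacements must also be small. Only the
first requirement is a real obstruction to \eqref{eq:main}, and it affects only the
centering. The heights of the free walk form an exclusion process with drift
$(q-1)/(q+1)$. This suggests that the profile $1-F_1$ persists somewhat below
$q=n^{2/3}$, around the time $2n(q+1)/(q-1)$. We have not proved this.
\end{remark}

\end{document}
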